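\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\nb}{\mathcal{N}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\spin}{\mathfrak{s}}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\title{Undecidability of smooth sliceness for knots in a 3--manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
There is a compact smooth 4--manifold $W$ with infinite cyclic fundamental group for which no
algorithm decides whether a null-homotopic knot in $\partial W$ bounds a smooth disk in $W$. The
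manifold is the boundary connected sum of $S^1\times B^3$ with a fixed number of copies of
$S^2\times D^2$. In fact no algorithm separates the smoothly slice knots from those that bound no
locally flat disk. For links the same holds in a simply connected 4--manifold. The disks are built
by Andrews--Curtis moves from solutions of a Diophantine equation. Conversely, a solution is
recovered from an arbitrary disk using $L^2$--signatures and a mod~2 degree on varieties of unitary
representations.
\end{abstract}

\section{Introduction}

Schneiderman \cite{S1} used Wall's self-intersection invariant to define the algebraic self-linking
number $\mu(K)$ of a null-homotopic knot $K$ in a 3--manifold $M$. It is the first obstruction to
finding an embedded disk for $K$ in $M\times I$, and it vanishes exactly when $K$ bounds an immersed
disk whose double points are paired by Whitney disks. Much of \cite{S1} concerns the computation of
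such invariants, and the next obstruction is developed in \cite{S2}. The same approach applies to
knots in the boundary of any 4--manifold $W$. The question behind it is whether the obstructions can
be completed to an effective test for the existence of an embedded disk. We show that in general
they cannot.

There is an uninteresting way for such a test to fail. By Norman's trick, a knot in $\partial W$ is
slice in $W\#(S^2\times S^2)$ if and only if it is null-homotopic in $W$, so an unsolvable word
problem in $\pi_1W$ can be imported into the slicing problem. In our examples the group is $\Z$, the
intersection form is zero, and the knots are null-homotopic already in $\partial W$. The whole
difficulty lies in passing from an immersed disk to an embedded one.

\paragraph{Knots}
Fix a recursively enumerable set $S\subset\N$ which is not recursive, and put
$$
W_N:=(S^1\times B^3)\ \natural\ \big(\natural^N\, S^2\times D^2\big),\qquad
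\partial W_N=\#^{N+1}\,S^1\times S^2 .
$$

\begin{thm}\label{knot-thm}
There are an integer $N$ and an algorithm that assigns to each $\nu\in\N$ a null-homotopic knot
$K_\nu\subset\partial W_N$ such that the following are equivalent:
\begin{enumerate}
\item $\nu\in S$.
\item $K_\nu$ bounds a smoothly embedded disk in $W_N$.
\item $K_\nu$ bounds a locally flat embedded disk in $W_N$.
\end{enumerate}
\end{thm}

Thus sliceness in $W_N$ is undecidable and the slice genus in $W_N$ is not computable, in both the
smooth and the topological category. Moreover, any algorithm that accepts all smoothly slice knots,
and halts on every knot, accepts some knot that is not even topologically slice. Genus bounds in
boundary sums of $S^1\times B^3$ and $S^2\times D^2$ have been obtained from Khovanov homology
\cite{MMSW} and from Floer homology \cite{HR}. By Theorem~\ref{knot-thm}, no computable bound is
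sharp in $W_N$.

\paragraph{Links}
If more components are allowed, the 4--manifold can be simply connected.

\begin{thm}\label{link-thm}
There are integers $N$ and $k$ and an algorithm that assigns to each $\nu\in\N$ a $k$--component
link of null-homotopic knots in $\#^N S^1\times S^2$ with the following property. If $\nu\in S$ the
link bounds disjoint smooth disks in $\natural^N S^2\times D^2$, and if $\nu\notin S$ it does not
bound disjoint locally flat disks there.
\end{thm}

\paragraph{Self-linking numbers}
The knots of Theorem~\ref{knot-thm} are invisible to the first order theory of \cite{S1}. Their
slice disks, when they exist, cannot be confined to a collar; these knots are {\em deep slice} in
the sense of Klug and Ruppik \cite{KR}.

\begin{thm}\label{mu-thm}
For every $\nu$ the self-linking number $\mu(K_\nu)$ is zero, but $K_\nu$ bounds no locally flat
disk in $\partial W_N\times I$.
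\end{thm}

Our methods do not settle whether sliceness in $B^4$, or concordance in $M\times I$, is decidable.
They depend on the kernel of $\pi_1\partial W\to\pi_1W$ being large.

\paragraph{The method}
A Diophantine equation for ``$\nu\in S$'' is converted into a family of balanced presentations
$P(n)$, indexed by integer vectors $n$. If $\nu\in S$, some $P(n)$ is Andrews--Curtis trivial. If
$\nu\notin S$, every $P(n)$ has a non-trivial finite quotient. We then construct a single knot
$K_\nu$ which, for every $n$, is smoothly slice in a 4--manifold modelled on $P(n)$. When $P(n)$ is
Andrews--Curtis trivial that manifold is $W_N$. So the computation is done by isotopies of circles
in a 4--manifold, and no Whitney disk ever has to be embedded.

In the other direction, signatures force certain relations to hold in the nilpotent quotients of the
group of any slice disk. These relations determine a vector $n$. A non-trivial unitary
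representation of $P(n)$ would then extend over the group of the disk and descend to the ambient
fundamental group, which is too small to carry it.

\paragraph{Earlier work}
We know of no earlier undecidability theorem for smooth sliceness of knots that does not come from
the ambient fundamental group. For the state of the classical problem see \cite{Man}. Encoding
presentations in 4--manifolds goes back to Markov, and the link with handle moves is due to Andrews
and Curtis \cite{AC}. Bridson \cite{Br} and Lishak \cite{Li} built Andrews--Curtis trivial
presentations from hard instances of word problems. MacManus and Vankov \cite{MV} recently proved
that triviality of balanced presentations is undecidable. They use a triangle group to prevent
collapse, much as we do in Proposition~\ref{presentation-prop}. We do not use their theorem: we need
both Andrews--Curtis triviality and finite quotients, and we obtain them by allowing the parameter
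$n$.

The arithmetic in \ref{exp-subsec} is a version of a theorem of B\"uchi and Senger \cite{BS}, which
Ganardi and Lohrey applied to Baumslag--Solitar groups (see \cite[Appendix E]{BGZ}). Detecting
whether an infection curve survives in a 4--manifold by a $\rho$--invariant is the technique of
Cochran, Orr and Teichner \cite{COT1,COT2,CT} and of Harvey \cite{Ha}. Section~\ref{rep-sec} is
modelled on the degree argument of Gerstenhaber and Rothaus \cite{GR}. Real algebraic
representation varieties were applied to ribbon concordance by Agol \cite{Ag}, and deformations of
the trivial representation are studied in \cite{MW}. The sparse indices in \ref{knot-subsec} are a
device of B.\,H.~Neumann and H.~Neumann \cite{NN}.

\paragraph{Conventions}
Manifolds are compact and oriented, and smooth unless called topological. Tubular neighborhoods are
written $\nb(\cdot)$. A framed link {\em bounds framed disks} if its components bound disjoint
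embedded disks that induce the given framings. We put $[f,g]=fgf^{-1}g^{-1}$ and write
$\gamma_1G=G$, $\gamma_{q+1}G=[G,\gamma_qG]$. The groups $G/\gamma_qG$ are the {\em lower central
quotients} of $G$. A presentation and its group are denoted by the same symbol, and $0\in\N$.

\section{Preliminaries}

This section collects the facts we need about infection, nilpotent quotients and signatures.

\subsection{Infection}\label{infection-subsec}
Let $g$ be a framed link in a 3--manifold $Y_0$ and let $J\subset S^3$ be a knot. The {\em infection}
of $Y_0$ along $g$ by $J$ is the manifold $Y$ obtained by replacing a neighborhood of each component
of $g$ by a copy of the oriented exterior of $J$. The framing longitude is glued to a meridian of
$J$, and the meridian to a Seifert longitude. Collapsing each knot exterior to a solid torus gives a
map $Y\to Y_0$ which is a homology isomorphism and is onto on $\pi_1$.

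Suppose that $g$ bounds framed disks inside a 3--manifold $M$. A ball neighborhood of each disk is
still a ball after infection. Identifying the old and new balls rel boundary identifies the infected
manifold with $M$. A knot $U\subset M-g$ thereby becomes a new knot $K\subset M$, in which the
strands through each disk have been tied into untwisted parallel copies of $J$. The knot $K$ is
homotopic to $U$. If $U$ is null-homologous, zero surgery on $K$ is the infection of zero surgery
on $U$.

\subsection{Lower central quotients}
For any group $G$ and $q\ge2$ there is a natural exact sequence \cite{St}
\begin{equation}\label{stallings}
H_2(G)\to H_2(G/\gamma_qG)\to\gamma_qG/\gamma_{q+1}G\to0 .
\end{equation}
It yields Stallings' theorem: a homomorphism that is bijective on $H_1$ and onto on $H_2$ induces
isomorphisms of all lower central quotients. Recall also that a homomorphism which is onto on $H_1$
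is onto on all lower central quotients. The next lemma is well known; compare \cite{Ba}.

\begin{lem}\label{cyclic-lem}
Let $G$ be residually nilpotent, and suppose that some homomorphism from a free group of finite rank
to $G$ induces isomorphisms of all lower central quotients. Then every abelian subgroup of $G$ is
cyclic.
\end{lem}

\begin{proof}
Each non-trivial element of $G$ has a non-zero leading term in the free Lie ring
$\bigoplus_q\gamma_qG/\gamma_{q+1}G$. Commuting elements have commuting leading terms, and commuting
elements of a free Lie algebra over $\Q$ are linearly dependent. So the non-trivial elements of an
abelian subgroup all have the same degree $q$, and the subgroup embeds with rank at most one in the
finitely generated free abelian group $\gamma_qG/\gamma_{q+1}G$.
\end{proof}

\subsection{Signatures}
Let $Y$ be a closed 3--manifold and $\phi$ a homomorphism from $\pi_1Y$ to a torsion-free nilpotent
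group. If $\phi$ extends over a connected topological 4--manifold $V$ with $\partial V=Y$, then the
$L^2$--signature of $V$ minus its ordinary signature depends only on $(Y,\phi)$. This is the
invariant $\rho(Y,\phi)$; see \cite[Section 5]{COT1}. By \cite[Theorem 1.1]{Cha},
\begin{equation}\label{cha}
|\rho(Y,\phi)|\le 2\,b_2(V).
\end{equation}
The invariant is unchanged when the target group is enlarged, and is zero when $\phi$ is trivial.
Its value for zero surgery on a knot $J$, with the abelianization map, is written $\rho_0(J)$. This
is the average of the Levine--Tristram signature function \cite{COT2}. It is therefore additive
under connected sum, and equals $\pm4/3$ for a trefoil.

\section{Balanced presentations with integer parameters}

This section constructs the presentations $P(n)$. We repeatedly use the following fact, which holds
because an amalgamated product of finite groups is virtually free, hence residually finite.
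\begin{quote}
$(*)$ Two finite groups with a common subgroup embed in a finite group by maps that agree on that
subgroup.
\end{quote}

\subsection{Exponent equations}\label{exp-subsec}
Let
$$
B:=\langle a,b,c\mid bab^{-1}=a^2,\ cbc^{-1}=b^2\rangle .
$$
We consider integer variables $n_1,\dots,n_s$, each with a {\em base} $e_i\in\{a,b,c\}$. For a word
$w$ in the letters $a,b,c,m_1,\dots,m_s$ and $n\in\Z^s$, let $w(n)\in B$ be the result of
substituting $e_i^{n_i}$ for $m_i$.

\begin{lem}\label{exp-lem}
There are integers $s$ and $h$, bases $e_1,\dots,e_s$, and an algorithm assigning to each $\nu\in\N$
words $w_1,\dots,w_h$, such that:
\begin{enumerate}
\item If $\nu\in S$, there is an $n\in\Z^s$ with $w_j(n)=1$ for all $j$.
\item If $\nu\notin S$, then for each $n\in\Z^s$ some $w_j(n)$ is non-trivial in a finite quotient
of $B$.
\end{enumerate}
\end{lem}

\begin{proof}
Every recursively enumerable set is Diophantine \cite{Mat}. So $\nu\in S$ is equivalent to the
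solvability over $\N$ of a finite system of equations of the forms $z=\nu$, $z=1$, $z+z'=z''$ and
$zz'=z''$, in which only the constant $\nu$ varies. We rewrite this as a system over $\Z$ with two
kinds of equation:
\begin{itemize}
\item[(L)] $\sum_l\lambda_l\,2^{f_l}z_l=0$. Here $\lambda_l\in\Z$, each $z_l$ is $1$ or a variable
with base $b$, and each $f_l$ is $0$ or an integer multiple of a variable with base $c$.
\item[(P)] $z^+=2^z$, where $z$ has base $b$ and $z^+$ has base $a$.
\end{itemize}
Give the original variables base $b$. Linear equations have type (L), and an equation (P) with a new
variable $z^+$ expresses $z\ge0$. For $z,z',z''\ge0$, replace $zz'=z''$ by the following equations,
in which $q$ abbreviates $2^{2e}-1$:
\begin{gather*}
z+1+d_1=2^e,\qquad z'+1+d_2=2^e,\qquad z''+1+d_3=q,\qquad d_1,d_2,d_3\ge0,\\
qg=2^f-1,\qquad qg'=(2^f-1)z',\qquad g=z+qv,\qquad g'=z''+qv' .
\end{gather*}
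The new variables $e,f$ have base $c$ and the others have base $b$. The first line gives $e\ge1$,
$0\le z''<q$ and $0\le zz'\le(2^e-1)^2<q$. The second gives $g'=gz'$, so $z''\equiv zz'\pmod q$.
Hence $z''=zz'$. Conversely, if $z''=zz'$, take $e$ large and $f=2ez$. Then
$g=\sum_{0\le i<z}2^{2ei}\equiv z\pmod q$, and all the equations can be satisfied.

To (L) associate the word $\prod_l c^{f_l}(b^{z_l})^{\lambda_l}c^{-f_l}$, and to (P) the word
$b^zab^{-z}a^{-z^+}$, writing $m_i$ for $e_i^{n_i}$. Each defining relation of $B$, on its two
letters, presents $\Z[\frac12]\rtimes\Z$. In that group the word represents the element
$\xi\in\Z[\frac12]$ which is the difference of the two sides of its equation. This proves (i).

For (ii), some $\xi$ is non-zero. Let $d>1$ be odd and larger than the absolute value of its
numerator. Map $\langle a,b\rangle$ onto $\Z/(2^d-1)\rtimes\Z/d$, and map $\langle b,c\rangle$ onto
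$\Z/d\rtimes\langle2\rangle$, where $\langle2\rangle\le(\Z/d)^\times$. In both groups $b$ has order
$d$, so $(*)$ gives a finite quotient of $B$ containing both. Since $\xi$ is non-zero modulo $d$ and
modulo $2^d-1$, the word survives.
\end{proof}

\subsection{The presentations $P(n)$}
Let $E$ be the alphabet consisting of
$$
x_i,\ m_i\quad(1\le i\le s),\qquad a,\ b,\ c,\qquad u_{j1},\dots,u_{j5}\quad(1\le j\le h).
$$
Put $N=|E|=2s+3+5h$ and $k=N-s$. These numbers do not depend on $\nu$. Write
$\{f,g\}=fgf(gfg)^{-1}$ for the braid relator. Define words $r_1,\dots,r_k$ in $E$ as follows. For
$i\le s$ let $r_i=x_ie_i^{-1}$. The remaining words $r_{s+1},\dots,r_k$ are
$$
bab^{-1}a^{-2},\qquad cbc^{-1}b^{-2},\qquad c^{-1}\prod_{j=1}^h u_{j3}u_{j5}^{-1},
$$
together with five words for each $j\le h$:
\begin{equation}\label{chain}
\{w_j,u_{j1}\},\quad\{w_ju_{j1}w_j,\,u_{j2}\},\quad\{u_{j2},u_{j3}\},\quad
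\{u_{j3},u_{j4}\},\quad\{u_{j4},u_{j5}\}.
\end{equation}

\begin{defi}
For $n\in\Z^s$, let $P(n)$ be the balanced presentation
$$
P(n):=\langle E\mid m_1x_1^{-n_1},\dots,m_sx_s^{-n_s},\ r_1,\dots,r_k\rangle .
$$
\end{defi}

By a {\em move} we mean the replacement of one relator by a word that equals it, or its inverse,
modulo the other relators. A balanced presentation is {\em Andrews--Curtis trivial} if a sequence of
moves turns its list of relators into its list of generators.

\begin{prop}\label{presentation-prop}\
\begin{enumerate}
\item If $\nu\in S$, some $P(n)$ is Andrews--Curtis trivial.
\item If $\nu\notin S$, every $P(n)$ has a non-trivial finite quotient.
\item A homomorphism from the free group on $E$ to a nilpotent group that kills $r_{s+1},\dots,r_k$
also kills $a$, $b$ and $c$. Every $P(n)$ is perfect.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Take $n$ as in Lemma~\ref{exp-lem}(i). Each $w_j$ is trivial modulo the relators
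$m_ix_i^{-n_i}$, $x_ie_i^{-1}$ and the two relators of $B$. Since $\{1,u\}=u^{-1}$, the relators
\eqref{chain} can be replaced in turn by $u_{j1},\dots,u_{j5}$. The other relators can then be
replaced in turn by $c$, $b$, $a$, the $x_i$ and the $m_i$.

(ii) Choose $j$ and a finite quotient $Q$ of $B$ in which $w=w_j(n)$ has order $p\ge2$. Send $x_i$
to $e_i$ and $m_i$ to $e_i^{n_i}$. For $j'\ne j$, send $u_{j'1}$ to $w_{j'}(n)$ and
$u_{j'2},\dots,u_{j'5}$ to $w_{j'}(n)^3$. It remains to find elements $u_1,\dots,u_5$ of a finite
group containing $Q$ which satisfy \eqref{chain} and $c=u_3u_5^{-1}$. We enlarge $Q$ several times
using $(*)$.

First amalgamate with $\mathrm{SL}_2(\Z/p)/\{\pm I\}$, identifying $w$ with
$\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, and put
$u_1=\left(\begin{smallmatrix}1&0\\-1&1\end{smallmatrix}\right)$. Then $\{w,u_1\}=1$ and $wu_1w$ is
an involution. Next amalgamate with a dihedral group along $\langle c\rangle$, so that
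$c=u_3u_5^{-1}$ for involutions $u_3$ and $u_5$.

Finally, any two involutions $f,f'$ in a finite group satisfy $\{f,u\}=\{u,f'\}=1$ for some $u$ in a
larger finite group. If $f=f'$, take $u=f$. Otherwise the dihedral group $\langle f,f'\rangle$
embeds in the Coxeter group on $f,u,f'$ in which $fu$ and $uf'$ have order~3. That group is finitely
generated and linear, so the dihedral group also embeds in a finite quotient of it, and $(*)$
applies. Using this for the pairs $(wu_1w,u_3)$ and $(u_3,u_5)$ gives $u_2$ and $u_4$. The resulting
image of $P(n)$ contains $w\ne1$.

(iii) A group generated by $f,g$ with $\{f,g\}=1$ has cyclic abelianization, in which $f=g$. If it
is nilpotent it is therefore cyclic, and $f=g$. So in a nilpotent group the relators give
$u_{j3}=u_{j5}$, then $c=1$, $b=1$ and $a=1$. In the abelianization of $P(n)$ it follows that the
$x_i$, the $m_i$, the $w_j$ and all the letters $u_{jl}$ vanish too.
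\end{proof}

\section{The knots $K_\nu$ and their slice disks}\label{construction-sec}

This section defines $K_\nu$ and proves that (i) implies (ii) in Theorem~\ref{knot-thm}.

\subsection{The 4--manifold}\label{W-subsec}
Let $\Sigma$ be a surface with boundary whose fundamental group is free on $E\cup\{t\}$. We take it
to contain disjoint punctured tori $T_1,\dots,T_s$, where $x_i$ and $m_i$ are represented by simple
closed curves in $T_i$ that meet once. Put
$$
H:=\Sigma\times D^2\cong\natural^{N+1}S^1\times B^3,\qquad M:=\partial H,
$$
and regard the $T_i$ as lying in $\Sigma\times\{1\}\subset M$. The curve $\beta_i=\partial T_i$
represents $[x_i,m_i]$. Dehn twisting the curve $m_i$ along the curve $x_i$ gives a non-separating
simple closed curve $\delta_i(n)\subset T_i$ that represents $m_ix_i^{-n_i}$. All these curves are
framed by $\Sigma$.

Spin structures on $\Sigma$ correspond to quadratic refinements $\mathsf q$ of the mod~2
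intersection form, and $\mathsf q$ vanishes on a simple closed curve exactly when the induced spin
structure on the curve bounds \cite{Jo}. Choose one with $\mathsf q(x_i)=1$ and $\mathsf q(m_i)=0$,
and let $\spin$ be the resulting spin structure on $H$. Then
$\mathsf q(\delta_i(n))=n_i^2+n_i=0$. So, for every $n$, the structure $\spin$ extends over
2--handles attached along the $\delta_i(n)$.

Call an orientation-preserving embedding $H\to S^1\times S^3$ {\em standard} if it sends $t$ to a
generator of $\pi_1$, sends each letter of $E$ to $1$, and pulls some spin structure back to
$\spin$. Standard embeddings exist, because twisting the 1--handles changes the induced spin
structure at will.

\begin{lem}\label{standard-lem}
Any two standard embeddings differ by a diffeomorphism of $S^1\times S^3$. Their closed complements
are diffeomorphic to $W_N$.
\end{lem}

\begin{proof}
After reflecting both factors and twisting along $S^3$ if necessary, the two embeddings involve the
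same generator and the same spin structure. Their restrictions to a spine of $H$ are homotopic,
hence isotopic. The remaining ambiguity is an element of $\pi_1\mathrm{SO}(3)$ for each 1--handle,
and this is detected by the spin structure. Removing a neighborhood of the circle $t$ leaves
$S^1\times B^3$. Each of the $N$ trivial loops then contributes a summand $S^2\times D^2$.
\end{proof}

From now on $W=W_N$ is the complement of a fixed standard embedding, so $\partial W=M$. The map
$\pi_1M\to\pi_1W=\Z$ is the exponent sum of $t$.

\subsection{The knots}\label{knot-subsec}
Let $U$ be the boundary of a small disk in $M-\bigcup T_i$, and let $Y_0=M\#(S^1\times S^2)$ be zero
surgery on $U$. Then $F:=\pi_1(M-U)=\pi_1Y_0$ is free on $E\cup\{t,y\}$, where $y$ is a meridian of
$U$. Put $y_\ell=t^\ell yt^{-\ell}$. For $1\le j\le k$ and $1\le l\le 6$ let
$\alpha(j,l)=2^{6(j-1)+l}$, and define
$$
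\Theta_j:=[y_{\alpha(j,1)},y_{\alpha(j,2)}]\,[y_{\alpha(j,3)},y_{\alpha(j,4)}]\,
[y_{\alpha(j,5)},y_{\alpha(j,6)}],\qquad R_j:=r_j\Theta_j^{-1}.
$$
Represent the words $R_j$ by disjoint knots in $M-(U\cup\bigcup T_i)$. This is possible because each
$T_i$ has a 1--dimensional spine. Frame these knots so that $\spin$ would extend over 2--handles
attached along them. We use the symbols $\beta_i$ and $R_j$ both for the curves and for the words.

For each $v\in\{\beta_1,\dots,\beta_s,R_1,\dots,R_k\}$ and each $\epsilon\in\{0,1\}$ we build a
punctured torus in $M-U$ by plumbing two annuli. The first is a neighborhood of a meridian in the
torus $\partial\nb(U)$. The second is the framing annulus of a parallel copy of $v$, pushed by a
finger along an arc until it crosses the first. Choose the arc so that the two cores, based at their
crossing, are simultaneously conjugate in $F$ to $y_\epsilon$ and $v$. Using different meridians,
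different parallel copies and disjoint arcs, we make all these punctured tori disjoint from each
other and from the interior of $\nb(U)$.

Their boundaries, with the surface framings, will be called the {\em guards}. Up to conjugation and
inversion, the guard for $(v,\epsilon)$ represents $[v,y_\epsilon]\in F$.

\begin{lem}\label{guard-lem}
The guards bound framed disks inside $M$. They also bound framed disks in any 4--manifold with
boundary $Y_0$ in which the link formed by the $\beta_i$ and $R_j$ bounds framed disks.
\end{lem}

\begin{proof}
For the first statement, compress each punctured torus along a meridian disk of $\nb(U)$. For the
second, the cores of the second annuli form a framed link that is isotopic in $Y_0$ to a union of
parallel copies of the $\beta_i$ and $R_j$. So these cores bound framed disks in the 4--manifold.
Compress the punctured tori along those disks, and push the interiors off the boundary.
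\end{proof}

\begin{defi}
Put $L=2^{6k+2}$, and let $J$ be the connected sum of $2LN$ right-handed trefoils. The knot
$K_\nu\subset M$ is obtained from $U$ by infection along the guards by $J$, as in
\ref{infection-subsec}.
\end{defi}

The knot $K_\nu$ is null-homotopic. Only the words $r_j$ depend on $\nu$, and each step above can be
carried out on a diagram in a fixed surgery picture of $M$. So $K_\nu$ is computable from $\nu$.

\subsection{Infection inside a closed 4--manifold}

\begin{lem}\label{ambient-lem}
Let $H$ be embedded in a closed 4--manifold $X$. Suppose that the 0--framed unknot $U$, together
with the curves $\beta_i$ and $R_j$, bounds framed disks in $X-\operatorname{int}H$. Then there is
another embedding of $H$ in $X$, equal to the first near a spine, in whose complement $K_\nu$ bounds
a smooth disk.
\end{lem}

\begin{proof}
Let $Z$ be the union of $H$ with a neighborhood of the disk for $U$, so that $\partial Z=Y_0$. By
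Lemma~\ref{guard-lem}, each guard bounds a disk $D_-$ pushed from $M$ slightly into $H$, and a disk
$D_+$ outside $Z$. The framings agree, so the spheres $D_-\cup D_+$ have disjoint neighborhoods
$S^2\times D^2$, each meeting $Z$ in $D_-\times D^2$.

Write $S^4=B_-^4\cup_{S^3}B_+^4$, and let $J_0\subset S^3$ be an unknot. Then
$$
(S^2\times D^2,\ D_-\times D^2)\cong(S^4-\nb(J_0),\ B^4_--\nb(J_0)),
$$
with the longitude of the guard corresponding to a meridian of $J_0$ in $S^3$. Frame $J_0$ and $J$ in
$S^4$ by their Seifert framings and the normal to $S^3$. These framed circles are isotopic in $S^4$,
since both bound framed surfaces and so both carry the bounding framing. This identifies
$S^4-\nb(J)$ with $S^4-\nb(J_0)$ rel boundary. In each $S^2\times D^2$, replace $B^4_--\nb(J_0)$ by
the copy of $B^4_--\nb(J)$. We obtain submanifolds $H'\subset Z'$ of the same manifold $X$. Here
$\partial H'$ is the infection of $M$, and $Z'$ is $H'$ with a 2--handle attached along $U$.

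It remains to identify $H'$. The change to $H$ takes place in disjoint 4--balls, each a collar on a
ball neighborhood of a guard disk in $M$. Removing $D_-\times D^2$ from such a 4--ball leaves
$S^1\times B^3$. Gluing in $B^4_--\nb(J)$ attaches a 2--handle along a meridian of $D_-$ with a local
knot tied in it. This handle runs geometrically once over the 1--handle, so the result is a 4--ball
again. The identification $\partial H'\cong M$ of \ref{infection-subsec} therefore extends, by
Cerf's theorem, to a diffeomorphism $H'\cong H$ that is the identity outside these 4--balls. It
carries $U$ to $K_\nu$. The core of the 2--handle of $Z'$ is the required disk.
\end{proof}

\subsection{Construction of the disks}

\begin{prop}\label{slice-prop}
If $\nu\in S$, then $K_\nu$ bounds a smooth disk in $W$.
\end{prop}

\begin{proof}
Choose $n$ with $P(n)$ Andrews--Curtis trivial. Add an external collar $M\times[0,1]$ to $H$, and
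attach 2--handles along the curves $\delta_i(n)\times\{1\}$. Call the result $H_n$. Let $X$ be
obtained from the double of $H_n$ by surgery on the framed circles $R_j\times\{\frac13\}$. By our
choices of framings, $\spin$ extends over $X$.

The hypothesis of Lemma~\ref{ambient-lem} holds, as the following disjoint disks show. The curve
$R_j$ runs along the collar to level $\frac13$ and is capped off by the surgery. The curve $U$ runs
to level $\frac23$ and is capped off by its small disk. The curve $\beta_i$ runs to level $1$ and is
capped off by $T_i$, compressed along the core of the 2--handle on $\delta_i(n)$.

Now $X$ is the boundary of the 5--dimensional handlebody obtained from $H_n\times I$ by attaching
2--handles along the $R_j$. Since $y$ is trivial in $\pi_1H$, this handlebody realizes the
presentation $P(n)$ with one additional free generator $t$. A move on a relator is realized by an
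isotopy of the corresponding attaching circle. Indeed, that circle lies in the boundary of the union
of the other handles. This boundary is a 4--manifold whose group is presented by the other relators,
and homotopic circles in it are isotopic. After the moves the 2--handles cancel the 1--handles
indexed by $E$, leaving $S^1\times B^4$.

So $X\cong S^1\times S^3$, and the embedding of $H$ is standard. The embedding given by
Lemma~\ref{ambient-lem} agrees with it near a spine, so it is standard too. By
Lemma~\ref{standard-lem}, its complement is diffeomorphic to $W$ rel $M$.
\end{proof}

\section{Relations forced by the guards}

We now turn to arbitrary locally flat disks. They have normal bundles \cite[Section 9.3]{FQ}, so
their exteriors are compact topological 4--manifolds. This section shows that the guards die in the
lower central quotients of such an exterior.

\subsection{The group of an exterior}

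\begin{prop}\label{forcing-prop}
Let $Y_*$ be a connected sum of copies of $S^1\times S^2$, with fundamental group $\Phi$, and let
$Y$ be its infection by $J$ along a framed link $g$. Let $V$ be a connected topological 4--manifold
with boundary $Y$. Assume that $H_1(V)$ is free abelian, that $H_2(Y)\to H_2(V)$ is onto, and that
$|\rho_0(J)|>2b_2(V)$. Put $G=\pi_1V/\bigcap_q\gamma_q\pi_1V$. Then:
\begin{enumerate}
\item The map $\pi_1Y\to G$ factors through the collapse $\pi_1Y\to\Phi$.
\item A homomorphism from a free group to $G$ that is bijective on $H_1$ induces isomorphisms of all
lower central quotients.
\item The map $\Phi\to G$ kills every component of $g$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\pi=\pi_1V$. By Stallings' theorem the surjection $\pi_1Y\to\Phi$ induces isomorphisms of
lower central quotients. So its kernel lies in every $\gamma_q\pi_1Y$, which gives (i).

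The map $H_2(Y)\to H_2(\pi/\gamma_q\pi)$ factors through $H_2(\Phi)=0$. Since $H_2(Y)$ maps onto
$H_2(V)$, and hence onto $H_2(\pi)$, the first map in \eqref{stallings} vanishes for $\pi$. So
$H_2(\pi/\gamma_q\pi)\cong\gamma_q\pi/\gamma_{q+1}\pi$ naturally, just as for a free group. Lift the
homomorphism in (ii) to $\pi$. Induction on $q$ and the five lemma then prove (ii).

In particular $\Lambda=G/\gamma_qG$ is torsion-free nilpotent. Let $\phi\colon\pi_1Y\to\Lambda$ be
the induced map, and let $p$ be the number of components of $g$ that survive in $\Lambda$. We claim
that $\rho(Y,\phi)=p\,\rho_0(J)$. By \eqref{cha} this forces $p=0$ for every $q$, which is (iii).

The claim is the usual infection formula \cite{COT2}; we recall the proof. Let $W_J$ be a
4--manifold with $\pi_1=\Z$, generated by the meridian, whose boundary is zero surgery on $J$. Fill
$Y_*$ by a 1--handlebody. For each component of $g$, glue on a copy of $W_J$ by identifying its
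surgery solid torus with a neighborhood of that component. The result has boundary $Y$, and $\phi$
extends over it. Take coefficients in $\Q$ or in the skew field of fractions of $\Q\Lambda$. The
handlebody and the solid tori have no second homology, and the first homology of each solid torus is
zero or injects into that of $W_J$. By Mayer--Vietoris, the intersection form is the orthogonal sum
of the forms of the copies of $W_J$. A copy has signature defect $\rho_0(J)$ if its fundamental
group injects into $\Lambda$. Otherwise that group maps trivially and the defect is zero.
\end{proof}

The homological hypotheses will be checked using the following observation.

\begin{lem}\label{homology-lem}
Let $W'$ be a boundary sum of copies of $S^1\times B^3$ and $S^2\times D^2$. Let $V$ be the exterior
of $p$ disjoint locally flat disks in $W'$ bounded by null-homologous knots. Then $\partial V$ is
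zero surgery on these knots, $H_1(V)\cong H_1(W')\oplus\Z^p$ with the meridians as a basis of
$\Z^p$, $H_2(V)\cong H_2(W')$, and $H_2(\partial V)\to H_2(V)$ is onto. The quotient of $\pi_1V$ by
the meridians is $\pi_1W'$.
\end{lem}

\begin{proof}
The intersection form of $W'$ is zero, so the disks induce the zero framings. The manifold $W'$ is
obtained from $V$ by attaching $p$ 2--handles along the meridians. This gives the last statement and
an exact sequence
$$
0\to H_2(V)\to H_2(W')\to\Z^p\to H_1(V)\to H_1(W')\to0 .
$$
Every class in $H_2(W')$ is represented by a surface in $\partial W'$. The surface can be tubed off
the knots, since they are null-homologous. So $H_2(\partial V)\to H_2(W')$ is onto, and the
remaining statements follow.
\end{proof}

\subsection{Proof of Theorem~\ref{mu-thm}}
Each guard disk meets $U$ twice, so $K_\nu$ is homotopic to $U$ by untying a pair of strands inside
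each of several disjoint balls. A double point of a strand with itself has trivial group element.
The double points between the two strands in one ball all have the same group element, up to
inversion. Their signed count is the linking number of the strands, which is zero. Hence
$\mu(K_\nu)=0$.

A locally flat disk in $M\times I$ would give one in $H$. By Lemma~\ref{homology-lem},
Proposition~\ref{forcing-prop} applies to its exterior, and $F\to G$ is bijective on $H_1$. By part
(ii) and the residual nilpotence of $F$, this map is injective. By part (iii) it kills
$[\beta_1,y]\ne1$. This is a contradiction.\qed

\section{Extending unitary representations}\label{rep-sec}

A perfect group cannot be detected by nilpotent quotients directly. This section shows that the
nilpotent quotients of a group, together with a normal generation condition, nevertheless control
representations far from the trivial one.

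Fix $d\ge2$. For a finitely generated group $G$, let $\Rep(G)$ be the compact real algebraic set of
homomorphisms $G\to\SU(d)$. If $\Gamma$ is presented with a finite generating set $\mathcal X$ and
$m$ relators, then $\Rep(\Gamma)$ is the preimage of the identity under the {\em relator map}
$\SU(d)^{\mathcal X}\to\SU(d)^m$. A representation is {\em regular} if the relator map is a
submersion at it.

\begin{prop}\label{extension-prop}
Let $\theta\colon\Gamma\to G$ be a homomorphism from a finitely presented group to a finitely
generated group. Suppose that $\theta$ induces isomorphisms of all lower central quotients and that
its image normally generates $G$. Let $\sigma_\lambda$, $0\le\lambda\le1$, be a continuous path in
$\Rep(\Gamma)$ such that $\sigma_0$ is trivial and $\sigma_\lambda$ is regular for $0<\lambda<1$.
Then $\sigma_1$ lies in the image of $\theta^*\colon\Rep(G)\to\Rep(\Gamma)$.
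\end{prop}

We use two facts from real algebraic geometry. The first is curve selection: a point in the closure
of a semialgebraic set is the endpoint of an analytic arc whose other points lie in the set
\cite[Proposition 8.1.13]{BCR}. The second is due to Borel and Haefliger: in a semialgebraic
triangulation of a compact real algebraic set of dimension $D$, the sum of the $D$--simplices is a
cycle mod~2 \cite[Proposition 11.3.1]{BCR}.

\subsection{Proof of Proposition~\ref{extension-prop}}

\paragraph{Near the trivial representation}
We first show that $\theta^*$ is a homeomorphism over a neighborhood of the trivial representation.
Let $z=(z_1,\dots,z_e)$ generate $G$. By normal generation, $G$ has relations
$z_i=v_i(\mathcal X,z)$, where each $v_i$ is a product of conjugates of letters of
$\mathcal X^{\pm1}$. Consider the equations $z_i=v_i(\sigma,z)$ for $\sigma\in\SU(d)^{\mathcal X}$
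and $z\in\SU(d)^e$.

Since $v_i(1,z)=1$ identically, the only solution over $\sigma=1$ is $z=1$, and the implicit
function theorem applies there. As $\SU(d)^e$ is compact, there is an open semialgebraic
neighborhood $\mathcal O$ of $1$ over which there is exactly one solution $z=\eta(\sigma)$. The
function $\eta$ is analytic and semialgebraic, and $\eta(1)=1$.

Let $\Gamma^+$ be obtained from $\Gamma$ by adjoining the generators $z_i$ and the relations
$z_i=v_i$. Then $\theta$ factors as $\Gamma\to\Gamma^+\to G$. The first map is onto on $H_1$, hence
on lower central quotients. So both maps induce isomorphisms of lower central quotients.
Consequently a word $\omega(\mathcal X,z)$ that is trivial in $G$ is equal in $\Gamma^+$, for every
$q$, to a word in the $q$th lower central subgroup of the free group. Such a word, evaluated on
unitary matrices within $\varepsilon$ of $1$, is $1+O(\varepsilon^q)$. Therefore
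$$
\omega(\sigma,\eta(\sigma))=1+O(\|\sigma-1\|^q)\qquad\text{on }\Rep(\Gamma)\cap\mathcal O,
\text{ for every }q.
$$
It follows that $\omega(\sigma,\eta(\sigma))=1$ identically along every analytic arc in
$\Rep(\Gamma)\cap\mathcal O$ that starts at $1$. By curve selection, it equals $1$ on a neighborhood
of $1$ in $\Rep(\Gamma)$.

By the Hilbert basis theorem, finitely many such words $\omega$ define $\Rep(G)$. So, after
shrinking $\mathcal O$, the part of $\Rep(G)$ lying over $\Rep(\Gamma)\cap\mathcal O$ is exactly the
graph of $\eta$ over that set.

\paragraph{The mod 2 degree}
The regular representations form an open semialgebraic subset of $\Rep(\Gamma)$, which is a manifold
of some dimension $D$. Let $\mathcal C$ be its component containing the interior of the path. Then
$\mathcal C\cap\mathcal O$ is non-empty. Its preimage in $\Rep(G)$ is semialgebraic of dimension
$D$, so the Zariski closure $\mathcal Z\subset\Rep(G)$ of that preimage is a compact algebraic set
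of dimension $D$. Let $[\mathcal Z]\in H_D(\mathcal Z;\Z/2)$ be the sum of its $D$--simplices.

For $\sigma\in\mathcal C$, consider the image of $[\mathcal Z]$ under $\theta^*$ in
$$
H_D\big(\Rep(\Gamma),\,\Rep(\Gamma)-\{\sigma\};\,\Z/2\big)\cong\Z/2 .
$$
This element is locally constant in $\sigma$, hence constant on $\mathcal C$. Over
$\mathcal C\cap\mathcal O$ the map $\mathcal Z\to\Rep(\Gamma)$ is a homeomorphism. Taking $\sigma$
there, with preimage in the interior of a $D$--simplex, shows that the constant is $1$. So
$\theta^*(\mathcal Z)$ contains $\mathcal C$. Being compact, it contains $\sigma_1$ as well.\qed

\subsection{Paths of commutators}
To produce regular paths we need two properties of the commutator map of $\SU(d)$.

\begin{lem}\label{commutator-lem}\
\begin{enumerate}
\item There is a path $(C_\lambda,D_\lambda)$, $0\le\lambda\le1$, in $\SU(d)^2$ starting at $(1,1)$,
such that the commutator map is a submersion at $(C_\lambda,D_\lambda)$ for all $\lambda>0$.
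\item If $f\colon[0,1]\to\SU(d)$ is analytic and $f(0)=f(1)=1$, then $f=[A,B]$ for continuous paths
$A,B$ in $\SU(d)$ with $A(0)$ and $A(1)$ central.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The commutator map is a submersion at any pair with finite centralizer \cite{Go}. Take
$C_\lambda=\exp\lambda\xi$ and $D_\lambda=\exp\lambda\xi'$ for small $\xi,\xi'\in\mathfrak{su}(d)$,
where $\xi$ is diagonal with distinct entries and every off-diagonal entry of $\xi'$ is non-zero.
Only scalars commute with both.

(ii) An analytic path of normal matrices has analytic eigenvalues and eigenprojections
\cite[Theorem II.1.10]{Ka}. So $f=P\operatorname{diag}(e^{i\psi_1},\dots,e^{i\psi_d})P^{-1}$, with
$P$ unitary and $P,\psi_l$ continuous. We may take $\psi_l(0)=0$, and then $\sum\psi_l=0$
throughout. Solve the linear equations $\varphi_l-\varphi_{l-1}=\psi_l$, with indices mod $d$,
subject to $\sum\varphi_l=0$. Put $\Delta=\operatorname{diag}(e^{i\varphi_l})$, and let $\Pi$ be the
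cyclic permutation matrix, rescaled to have determinant $1$. Then $A=P\Delta P^{-1}$ and
$B=P\,\Pi P^{-1}$ satisfy $[A,B]=f$. At both endpoints $\Delta$ commutes with $\Pi$, so it is
scalar.
\end{proof}

\section{Proof of Theorem~\ref{knot-thm}}\label{proof-sec}

By Proposition~\ref{slice-prop}, (i) implies (ii), and clearly (ii) implies (iii). Suppose that
$K_\nu$ bounds a locally flat disk in $W$ and that $\nu\notin S$. We derive a contradiction.

\subsection{Passing to a cover}
The $L$--fold cyclic cover $\widetilde W$ of $W$ is diffeomorphic to $W_{LN}$. The disk lifts to $L$
disjoint disks bounded by null-homotopic knots. Let $V$ be their exterior, and let
$G=\pi_1V/\bigcap_q\gamma_q\pi_1V$. The boundary of $V$ is obtained from the corresponding cover of
$Y_0$ by infection along all lifts of the guards.

For $v\in F$ write $v^{(\ell)}=t^\ell vt^{-\ell}$. The fundamental group $\Phi\le F$ of the cover of
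$Y_0$ is free on
$$
\tau:=t^L,\qquad y_\ell,\qquad E^{(\ell)}:=\{e^{(\ell)}:e\in E\}\qquad(0\le\ell<L),
$$
and $y_{\ell+L}=\tau y_\ell\tau^{-1}$. By Lemma~\ref{homology-lem}, $H_1(V)$ has basis
$\tau,y_0,\dots,y_{L-1}$, and $b_2(V)=LN$. Since $|\rho_0(J)|=\frac83LN$,
Proposition~\ref{forcing-prop} applies. It gives a homomorphism $\Phi\to G$ that kills the lifted
guards, and we use the same symbols for elements of $\Phi$ and their images. By
Lemma~\ref{cyclic-lem}, abelian subgroups of $G$ are cyclic. Since $\pi_1\widetilde W=\Z$,
\begin{equation}\label{ambient}
G/\langle\!\langle y_0,\dots,y_{L-1}\rangle\!\rangle\ \text{ is cyclic, generated by }\tau .
\end{equation}

\subsection{Recovering the integers}\label{integer-subsec}
Fix $\ell$ with $0\le\ell<L$, and let $v$ be one of the $\beta_i$ or $R_j$. The guards say that
$v^{(\ell)}$ commutes in $G$ with $y_\ell$ and with $y_{\ell+1}$. The group
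$\langle v^{(\ell)},y_\ell\rangle$ is cyclic and $y_\ell$ is primitive in $H_1(G)$, so $v^{(\ell)}$
is a power of $y_\ell$. Likewise it is a power of $y_{\ell+1}$. These two elements are independent in
$H_1(G)$, so $v^{(\ell)}=1$. Thus in $G$
\begin{equation}\label{forced}
[x_i^{(\ell)},m_i^{(\ell)}]=1,\qquad r_j^{(\ell)}=\Theta_j^{(\ell)} .
\end{equation}

We claim that $x_i^{(\ell)}$ generates the cyclic group $\langle x_i^{(\ell)},m_i^{(\ell)}\rangle$.
By Proposition~\ref{forcing-prop}(ii), $\gamma_2G/\gamma_3G\cong\Lambda^2H_1(G)$. The $6k$ indices
$\ell+\alpha(j,l)$ are distinct mod $L$, so $\Theta_1^{(\ell)},\dots,\Theta_k^{(\ell)}$ are part of
a basis of this group. Let $Q$ be the quotient of $G/\gamma_3G$ by the central elements
$\Theta_j^{(\ell)}$ with $j>s$. By \eqref{forced} and Proposition~\ref{presentation-prop}(iii), the
elements $a^{(\ell)},b^{(\ell)},c^{(\ell)}$ die in $Q$. Hence $x_i^{(\ell)}=\Theta_i^{(\ell)}$ in
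$Q$, and this is a primitive element of the free abelian group $\gamma_2Q$.

Write $x_i^{(\ell)}=g^p$, where $g$ generates $\langle x_i^{(\ell)},m_i^{(\ell)}\rangle$. Then
$p\ne0$. As $H_1(Q)=H_1(G)$ is torsion-free, $g$ maps into $\gamma_2Q$. Primitivity now gives
$p=\pm1$, proving the claim. So there is a vector $n^{(\ell)}\in\Z^s$ with
$$
m_i^{(\ell)}=\big(x_i^{(\ell)}\big)^{n_i^{(\ell)}}\quad\text{in }G\qquad(1\le i\le s).
$$

Let $\Gamma$ be the group whose generators are the above basis of $\Phi$ and whose relators are
\begin{equation}\label{block}
m_i^{(\ell)}\big(x_i^{(\ell)}\big)^{-n_i^{(\ell)}}\quad(1\le i\le s),\qquad
r_j^{(\ell)}\big(\Theta_j^{(\ell)}\big)^{-1}\quad(1\le j\le k),
\end{equation}
for $0\le\ell<L$. We call \eqref{block} the $\ell$th {\em block} of relators. We have constructed a
homomorphism $\theta\colon\Gamma\to G$. Its image normally generates $G$, by \eqref{ambient}.

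The exponent sum matrix of the $\ell$th block in the letters $E^{(\ell)}$ is that of
$P(n^{(\ell)})$, which is unimodular since that presentation is balanced and perfect. So the free
group on $\tau,y_0,\dots,y_{L-1}$ maps onto $H_1(\Gamma)$, hence onto each lower central quotient of
$\Gamma$. By Proposition~\ref{forcing-prop}(ii), the composite to $G$ induces isomorphisms of lower
central quotients. Therefore so does $\theta$.

\subsection{A regular path}
Since $\nu\notin S$, the perfect group $P(n^{(0)})$ has a non-trivial finite quotient. So it has a
non-trivial representation $\chi$ in some $\SU(d)$. Define $\sigma_1\in\Rep(\Gamma)$ by using $\chi$
on the letters $E^{(0)}$ and sending all other generators to $1$. We join $\sigma_1$ to the trivial
representation through regular representations.

\paragraph{Isolating one block}
Along the path, only the letters $E^{(0)}$ and the $6k$ letters $y_{\alpha(j,l)}$ will be allowed
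non-trivial values. Then the $\ell$th block is satisfied automatically for $0<\ell<L$. To see this,
consider a factor $[y_{\ell+\alpha},y_{\ell+\alpha'}]$ of $\Theta_j^{(\ell)}$, where
$\alpha\ne\alpha'$. It can be non-trivial only if $\ell+\alpha\equiv\bar\alpha$ and
$\ell+\alpha'\equiv\bar\alpha'$ mod $L$ for two of the chosen indices $\bar\alpha,\bar\alpha'$. All
four indices are powers of $2$ not exceeding $L/4$, so $\alpha+\bar\alpha'=\alpha'+\bar\alpha$ as
integers. An integer is a sum of two powers of $2$ in at most one way, so $\alpha=\bar\alpha$. This
gives $\ell=0$.

We give the six letters of $\Theta_j$ values of the form
$$
(y_{\alpha(j,1)},\dots,y_{\alpha(j,6)})\mapsto(A_j,B_j,C,D,D,C),
$$
so that $\Theta_j$ takes the value $[A_j,B_j]$.

\paragraph{Regularity}
A representation of this form is regular whenever the commutator map is a submersion at $(C,D)$.
Indeed, any prescribed first order variation of the relators can be attained in three steps. First
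vary the $m_i^{(0)}$ to attain the first $s$ relators of block $0$. Next vary $y_{\alpha(j,3)}$ and
$y_{\alpha(j,4)}$ to attain the relator $r_j^{(0)}\Theta_j^{-1}$; these letters occur in no other
relator of block $0$. Finally, for $\ell\ne0$, vary the letters $E^{(\ell)}$. They occur only in
block $\ell$, and since their values are $1$ the derivative in these letters is given by the
unimodular exponent sum matrix.

\paragraph{The path}
Choose $\xi_e\in\mathfrak{su}(d)$ with $\exp\xi_e=\chi(e)$ for $e\in E$, taking
$\xi_{m_i}=n_i^{(0)}\xi_{x_i}$. The assignments $\chi_\lambda(e)=\exp\lambda\xi_e$ satisfy the first
$s$ relators of block $0$. Each $\chi_\lambda(r_j)$ is an analytic loop based at $1$. Write it as
$[A_j(\lambda),B_j(\lambda)]$ using Lemma~\ref{commutator-lem}(ii). Starting from the trivial
representation, proceed as follows.
\begin{enumerate}
\item Move $(C,D)$ along the path of Lemma~\ref{commutator-lem}(i).
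\item Move $A_j$ to $A_j(0)$, and then $B_j$ to $B_j(0)$. The commutator $[A_j,B_j]$ stays trivial,
since $A_j(0)$ is central.
\item Follow $\chi_\lambda$ on $E^{(0)}$, together with $(A_j(\lambda),B_j(\lambda))$, for
$0\le\lambda\le1$.
\item Move $B_j$ to $1$, and then $A_j$ to $1$. The commutator stays trivial, since $A_j(1)$ is
central.
\item Reverse the first step.
\end{enumerate}
This is a path in $\Rep(\Gamma)$ ending at $\sigma_1$, and it is regular except possibly at its two
endpoints.

\subsection{The contradiction}
By Proposition~\ref{extension-prop}, $\sigma_1=\widehat\sigma\circ\theta$ for a representation
$\widehat\sigma$ of $G$. It kills every $y_\ell$, so by \eqref{ambient} its image is cyclic. But its
image contains the image of $\chi$, which is non-trivial and perfect. This contradiction shows that
(iii) implies (i).\qed

\section{Links in a simply connected 4--manifold}

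The letter $t$ served only to supply many independent meridians in a cover. For a link they are
available from the start.

\subsection{Proof of Theorem~\ref{link-thm}}
Repeat Section~\ref{construction-sec} without the letter $t$, and with $S^4$ in place of
$S^1\times S^3$. The complement of $H$ is then $\natural^NS^2\times D^2$. Let $U$ be a small
$k$--component unlink with meridians $y_1,\dots,y_k$, and put $\Theta_j=y_j$. For each
$v\in\{\beta_i,R_j\}$ take guards representing $[v,y_1]$ and $[v,y_2]$. Infect $U$ along the guards
by the sum of $2N$ right-handed trefoils.

If $\nu\in S$, the proofs of Lemma~\ref{ambient-lem} and Proposition~\ref{slice-prop} apply with a
disk for each component of $U$. The 5--dimensional handlebody is now $B^5$, and we obtain disjoint
smooth disks.

Conversely, suppose that the link bounds disjoint locally flat disks with exterior $V$. By
Lemma~\ref{homology-lem}, Proposition~\ref{forcing-prop} applies to $V$ itself. The group $G$ is
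normally generated by the $y_j$, which form a basis of $H_1(G)$. As in \ref{integer-subsec}, the
guards give $[x_i,m_i]=1$ and $r_j=y_j$ in $G$. By Proposition~\ref{presentation-prop}(iii), $x_i$
equals $y_i$ in $H_1(G)/\langle y_{s+1},\dots,y_k\rangle$, where it is primitive. So $x_i$ generates
the cyclic group $\langle x_i,m_i\rangle$, and $m_i=x_i^{n_i}$ for some $n\in\Z^s$.

This gives a homomorphism to $G$ from
$$
\Gamma=\langle E,\ y_1,\dots,y_k\mid m_ix_i^{-n_i},\ r_jy_j^{-1}\rangle .
$$
As before, it induces isomorphisms of lower central quotients, and its image normally generates. The
relators express the $m_i$ and $y_j$ in terms of the other generators. Hence $\Rep(\Gamma)$ is the
connected manifold $\SU(d)^k$, and all its points are regular. By
Proposition~\ref{extension-prop}, every representation of $\Gamma$ in $\SU(d)$ extends over $G$.

A representation of $P(n)$ is a representation of $\Gamma$ that kills the $y_j$. Its extension kills
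a normal generating set of $G$, so it is trivial. Thus the perfect group $P(n)$ has no non-trivial
finite quotient, and $\nu\in S$ by Proposition~\ref{presentation-prop}(ii).\qed

\begin{thebibliography}{MMSW}

\bibitem[Ag]{Ag} I. Agol, {\em Ribbon concordance of knots is a partial ordering}, Comm. Amer. Math.
Soc. 2 (2022).

\bibitem[AC]{AC} J.\,J. Andrews, M.\,L. Curtis, {\em Free groups and handlebodies}, Proc. Amer.
Math. Soc. 16 (1965).

\bibitem[Ba]{Ba} G. Baumslag, {\em Groups with the same lower central sequence as a relatively free
group II}, Trans. Amer. Math. Soc. 142 (1969).

\bibitem[BGZ]{BGZ} P. Bergstr\"a{\ss}er, M. Ganardi, G. Zetzsche, {\em A characterization of wreath
products where knapsack is decidable}, arXiv:2101.06132.

\bibitem[BCR]{BCR} J. Bochnak, M. Coste, M.-F. Roy, {\em Real algebraic geometry}, Springer (1998).

\bibitem[Br]{Br} M.\,R. Bridson, {\em The complexity of balanced presentations and the
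Andrews--Curtis conjecture}, arXiv:1504.04187.

\bibitem[BS]{BS} J.\,R. B\"uchi, S. Senger, {\em Definability in the existential theory of
concatenation and undecidable extensions of this theory}, Z. Math. Logik Grundlag. Math. 34 (1988).

\bibitem[Cha]{Cha} J.\,C. Cha, {\em Topological minimal genus and $L^2$--signatures}, Algebr. Geom.
Topol. 8 (2008); arXiv:math/0609411.

\bibitem[COT1]{COT1} T. Cochran, K. Orr, P. Teichner, {\em Knot concordance, Whitney towers and
$L^2$--signatures}, Ann. of Math. 157 (2003).

\bibitem[COT2]{COT2} T. Cochran, K. Orr, P. Teichner, {\em Structure in the classical knot
concordance group}, Comment. Math. Helv. 79 (2004).

\bibitem[CT]{CT} T. Cochran, P. Teichner, {\em Knot concordance and von Neumann
$\rho$--invariants}, Duke Math. J. 137 (2007).

\bibitem[FQ]{FQ} M. Freedman, F. Quinn, {\em Topology of 4--manifolds}, Princeton University Press
(1990).

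\bibitem[GR]{GR} M. Gerstenhaber, O. Rothaus, {\em The solution of sets of equations in groups},
Proc. Nat. Acad. Sci. USA 48 (1962).

\bibitem[Go]{Go} W. Goldman, {\em The symplectic nature of fundamental groups of surfaces}, Adv.
Math. 54 (1984).

\bibitem[Ha]{Ha} S. Harvey, {\em Homology cobordism invariants and the Cochran--Orr--Teichner
filtration of the link concordance group}, Geom. Topol. 12 (2008).

\bibitem[HR]{HR} M. Hedden, K. Raoux, {\em Knot Floer homology and relative adjunction
inequalities}, arXiv:2009.05462.

\bibitem[Jo]{Jo} D. Johnson, {\em Spin structures and quadratic forms on surfaces}, J. London Math.
Soc. 22 (1980).

\bibitem[Ka]{Ka} T. Kato, {\em Perturbation theory for linear operators}, Springer (1966).

\bibitem[KR]{KR} M. Klug, B. Ruppik, {\em Deep and shallow slice knots in 4--manifolds}, Proc. Amer.
Math. Soc. Ser. B 8 (2021).

\bibitem[Li]{Li} B. Lishak, {\em Balanced finite presentations of the trivial group}, J. Topol.
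Anal. 9 (2017).

\bibitem[MV]{MV} J.\,P. MacManus, V. Vankov, {\em Undecidability in two-relator presentations and
four-manifolds}, arXiv:2612.23192.

\bibitem[Man]{Man} C. Manolescu, {\em From knots to four-manifolds}, arXiv:2601.05425.

\bibitem[MMSW]{MMSW} C. Manolescu, M. Marengon, S. Sarkar, M. Willis, {\em A generalization of
Rasmussen's invariant, with applications to surfaces in some four-manifolds}, arXiv:1910.08195.

\bibitem[MW]{MW} J. March\'e, M. Wolff, {\em The parallelogram identity on groups and deformations
of the trivial character in $\mathrm{SL}_2(\mathbb C)$}, arXiv:1805.06293.

\bibitem[Mat]{Mat} Yu. Matiyasevich, {\em Hilbert's tenth problem}, MIT Press (1993).

\bibitem[NN]{NN} B.\,H. Neumann, H. Neumann, {\em Embedding theorems for groups}, J. London Math.
Soc. 34 (1959).

\bibitem[S1]{S1} R. Schneiderman, {\em Algebraic linking numbers of knots in 3--manifolds}, Algebr.
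Geom. Topol. 3 (2003) 921--968.

\bibitem[S2]{S2} R. Schneiderman, {\em Stable concordance of knots in 3--manifolds}, Algebr. Geom.
Topol. 10 (2010).

\bibitem[St]{St} J. Stallings, {\em Homology and central series of groups}, J. Algebra 2 (1965).

\end{thebibliography}

\end{document}
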